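\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\fh}{\mathfrak h}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Critical estimates in concave domains]{Critical Strichartz and Spectral Cluster Estimates in Concave Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
On a compact manifold with concave boundary, we prove the Strichartz, square function and spectral cluster estimates of the boundaryless case, for Dirichlet and for Neumann conditions. The critical exponents are included, among them the Keel--Tao and Stein--Tomas endpoints, and the concavity need not be strict. Concavity is also necessary for the critical spectral cluster estimate. As an application, the Schr\"odinger equation outside any smooth compact convex obstacle satisfies all the admissible Strichartz estimates with no loss of derivatives.
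\end{abstract}
\maketitle

\section{Introduction}
Let $(M,g)$ be a smooth compact Riemannian manifold of dimension $n\ge2$ with boundary $Y$, and let $\Delta\ge0$ be its Laplacian with Dirichlet or Neumann conditions. Near $Y$ write $g=ds^2+g_s$, where $s$ is the distance to $Y$. We call the boundary \emph{concave} if $\partial_sg_s|_{s=0}$ is positive semidefinite, and \emph{strictly concave} if it is positive definite. For example, removing a smooth convex body from a flat torus leaves a concave boundary.

We study the Schr\"odinger group $e^{-it\Delta}$ and the wave equation
\[
(D_t^2-\Delta)u=0,\qquad (u,\partial_tu)|_{t=0}=(f_0,f_1),
\]
where $D=-i\partial$. Sobolev spaces of data are defined by the powers of $1+\Delta$. Throughout,
\[
\theta=\frac12-\frac1q,\qquad \gamma=n\theta-\frac1p,\qquad q_n=\frac{2(n+1)}{n-1}.
\]
If there is no boundary, then for $2\le p\le\infty$ and $2\le q<\infty$ one has
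\begin{align}
\|u\|_{L^p([-1,1];L^q(M))}&\lesssim\|f_0\|_{H^\gamma}+\|f_1\|_{H^{\gamma-1}}, &&\text{if }\ \tfrac2p\le(n-1)\theta,\label{wave}\\
\|e^{-it\Delta/\lambda}f\|_{L^p([-1,1];L^q(M))}&\lesssim\lambda^\gamma\|f\|_{L^2}, &&\text{if }\ \tfrac2p\le n\theta.\label{schrod}
\end{align}
In \eqref{schrod}, $\lambda\ge1$ and $f$ is spectrally localized to $\sqrt\Delta\in[\lambda/2,2\lambda]$. See \cite{Kap,MSS,KT,T2} for the first estimate and \cite{BGT1} for the second. Let $\chi_\lambda$ be the spectral projection to $\sqrt\Delta\in[\lambda,\lambda+1)$. Still without boundary, for $q_n\le q\le\infty$ one has \cite{Sog,MSS}
\begin{align}
\|\chi_\lambda\|_{L^2(M)\to L^q(M)}&\lesssim\lambda^{n\theta-1/2},\label{cluster}\\
\|u\|_{L^q(M;L^2([-1,1]))}&\lesssim\|f_0\|_{H^{n\theta-1/2}}+\|f_1\|_{H^{n\theta-3/2}}.\label{square}
\end{align}
The Knapp example shows that the conditions on $2/p$, and the condition $q\ge q_n$, cannot be relaxed. Exponents are called \emph{critical} when equality holds in them.

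For a general boundary these estimates are known in smaller, subcritical ranges \cite{SS3,BSS1,BSS2}. For a strictly concave boundary with Dirichlet conditions, the Melrose--Taylor parametrix reaches the critical exponents. In that setting \eqref{cluster} and \eqref{square} are due to Grieser \cite{Gr} and Smith and Sogge \cite{SS1}. For $p>2$, \eqref{wave} is due to Smith and Sogge \cite{SS2} and \eqref{schrod} to Ivanovici \cite{I1}. For a strictly concave boundary with Neumann conditions, Blair \cite{B1,B2} proved all four estimates at subcritical exponents ($p>2$ in the Strichartz estimates), and expected the critical ones to hold as well. We prove that they do, add the endpoint $p=2$, and remove the assumption of strictness.

\begin{theorem}\label{thm:main}
If $Y$ is concave, then \eqref{wave}, \eqref{schrod}, \eqref{cluster} and \eqref{square} hold in the whole of the ranges stated above, for both boundary conditions. Conversely, if \eqref{cluster} holds at $q=q_n$ for one of the two conditions, then $Y$ is concave.
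\end{theorem}

The second fundamental form may therefore have variable rank, and may vanish to infinite order. The converse is the familiar whispering gallery example (cf.\ \cite{Gr,SS3}).

\begin{theorem}\label{thm:ext}
Let $\Omega\subset\RR^n$, $n\ge2$, be the exterior of a compact convex body with smooth boundary. If $2/p+n/q=n/2$, $2\le p\le\infty$ and $q<\infty$, then for both boundary conditions
\[
\|e^{-it\Delta}f\|_{L^p([-1,1];L^q(\Omega))}\lesssim\|f\|_{L^2(\Omega)}.
\]
For Dirichlet conditions and $n\ge3$, the interval $[-1,1]$ may be replaced by $\RR$.
\end{theorem}

For strictly convex obstacles, Dirichlet conditions and $p>2$, this is the theorem of \cite{I1}. In dimension three the Dirichlet endpoint follows from the dispersive estimates announced for such obstacles by Ivanovici and Lebeau \cite{IL}; see \cite{I2} for the ball, and \cite{II} for waves outside a cylinder. For $n\ge4$ dispersion fails even outside a ball \cite{IL,I2}. The preprint \cite{GT} announces an endpoint estimate for nontrapping obstacles; we have not verified it and do not use it. We do not treat time dependent coefficients, which are allowed in part of \cite{B2}, or the inhomogeneous estimate with two endpoint pairs.

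\subsection{Estimates in coordinates}
Both theorems come from a decomposition of quasimodes. Embed $M$ isometrically in a closed manifold $\widetilde M$ of dimension $n$. For a function $\phi$ on $X=M$, $\widetilde M$ or $Y$, and for $\mu,\Lambda\ge1$, put
\[
\|\phi\|_{\mu,\Lambda}=\|\phi\|_{L^2(X)}+\frac{\|(\Delta_X-\mu^2)\phi\|_{L^2(X)}}{\mu\min(\Lambda,\mu)},\qquad \|\phi\|_\mu=\|\phi\|_{\mu,1}.
\]
Fix a real even $\varrho\in C_c^\infty(-\frac12,\frac12)$ with $\varrho(0)=1$, and define, for $x>0$,
\begin{equation}\label{Jdef}
J_\pm v(x)=\frac12v(x)\pm\frac1{2\pi i}\,\mathrm{p.v.}\!\int\varrho(\sigma)e^{\sigma/2}v(e^\sigma x)\frac{d\sigma}\sigma .
\end{equation}
In the variable $\log x$ the integral is a truncated Hilbert transform. Hence $J_\pm$ are bounded on $L^q(0,\infty)$ for $1<q<\infty$.

\begin{theorem}[Decomposition of quasimodes]\label{thm:decomp}
Suppose $Y$ is concave. About each point of $Y$ there are coordinates $(x,y)$ on $\widetilde M$, defined at least for $|x|\le2\delta$, $|y|\le4\varepsilon$, in which $M=\{x\ge0\}$ and the following holds. Let $\cU=\{0\le x<\delta/4,\ |y|<\varepsilon\}$. If $\mu$ is large and $u\in D(\Delta)$ is supported in $\cU$, then
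\begin{equation}\label{decomp}
u=J_+v_++J_-v_-+\sum_{\ell\in2^{\mathbb Z}}\sum_{j\ge0}w_{\ell,j}\qquad\text{on }\cU,
\end{equation}
where $J_\pm$ act in $x$, and:
\begin{enumerate}
\item $v_\pm$ are functions on $\widetilde M$ with $\|v_\pm\|_\mu\lesssim\|u\|_\mu$.
\item $w_{\ell,j}$ is a function on $[0,\infty)\times Y$. It vanishes for $x\ge2\ell\mu^{-1/2}$ and is independent of $x$ for $x\le\frac12\ell\mu^{-1/2}$.
\item There are $c_\ell$ with $\sum c_\ell^2\lesssim\|u\|_\mu^2$ such that, with $\Lambda=4^j(\ell+\ell^{-1})^2$,
\[
\int_0^\infty\Lambda\|w_{\ell,j}(x,\cdot)\|_{\mu,\Lambda}^2+2^j\mu^{-1}\|D_xw_{\ell,j}(x,\cdot)\|_{\mu,\Lambda}^2\,dx\lesssim c_\ell^2 .
\]
\end{enumerate}
The series converges in $L^2(Y)$ for each $x>0$.
\end{theorem}

Thus $u$ consists of the outgoing part of one free quasimode, the incoming part of another, and a boundary layer. The known estimates on $\widetilde M$ control the first two terms, and those on $Y$ control the third. We need neither a diffractive parametrix nor the Christ--Kiselev lemma, which is why flat points and $p=2$ are allowed.

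Following \cite{B2}, we begin with localized energy estimates obtained from a normal form and a positive commutator. Our commutants are functions of the generator of dilations in $x$. Mourre \cite{Mo} used that generator to separate incoming from outgoing waves, and Soffer \cite{Sof} used the exact positivity of the commutator of its hyperbolic tangent with the Laplacian. The main difficulty is that the commutator has the wrong sign in $x<0$, a region which $v_\pm$ enter. We control that term by a one-dimensional estimate, proved by adapting the $TT^*$ argument of Stein and Wainger \cite{SW}. Measuring the boundary layer by its distance from the tangential characteristic set is an idea from Tataru's work on traces \cite{T1}.

\subsection{Organization of the paper}
Section~\ref{sec:energy} contains the localized energy estimates. Theorems~\ref{thm:decomp} and~\ref{thm:main} are proved in \S\ref{sec:stz}, and Theorem~\ref{thm:ext} in \S\ref{sec:ext}. Unlabelled norms are $L^2$ norms or operator norms on $L^2$. Inner products are linear in the first argument, and $\la a\ra=(1+a^2)^{1/2}$. We fix an even cutoff $\psi_0\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and put $\psi(x)=\psi_0(x)-\psi_0(2x)$.

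\section{Localized energy estimates}\label{sec:energy}

\subsection{Reduction to a normal form}\label{ss:normal}
Assume that $Y$ is concave. We first use a conformal change to make the normal force repulsive in a whole collar. Take normal coordinates $y$ on $Y$ about the given point, and set
\[
\varphi=C_1|y|^2-s^2,\qquad \tilde g=e^{2\varphi}g .
\]
Let $(x,y)$ be boundary normal coordinates for $\tilde g$. The boundary condition is $u=0$ or $\partial_xu=0$ at $x=0$. With $h=1/\mu$, the semiclassical principal symbol of $e^{-2\varphi}(h^2\Delta-1)$ is $\xi^2+r$, where
\[
r=\tilde g^{jk}(x,y)\eta_j\eta_k-e^{-2\varphi}=r_0(y,\eta)-xr_1(y,\eta)-x^2r_2(x,y,\eta).
\]
The normal derivative of $\varphi$ vanishes on $Y$. So $Y$ is also concave for $\tilde g$, and $r_1\ge0$. At the origin, the Riccati equation for the shape operator $\Sigma$ gives
\[
2r_2=4-6|\Sigma\eta|^2-2\,\widetilde{\sec}(\eta,\partial_x)|\eta|^2 .
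\]
There $\varphi=0$ and $d\varphi=0$. Hence $\Sigma$ is independent of $C_1$, while the sectional curvatures of $\tilde g$ and $g$ on these planes satisfy $\widetilde{\sec}=\sec-2C_1+2$. We fix $C_1$ large and then $\varepsilon$ small, so that $r_2(0,y,\eta)\ge1$ for $|y|\le4\varepsilon$ and all $\eta$.

Choose a smooth compactly supported $\psi_*(y,\eta)$ with values in $[0,1]$, supported in $|y|<4\varepsilon$ and equal to $1$ for $|y|\le3\varepsilon$, $|\eta|\le10$. Let $\Op$ be semiclassical Weyl quantization on $\cH=L^2(\RR^{n-1})$. Replace $x$ by $h^{1/2}x$ and divide the operator by $h$. This leads to the model
\begin{equation}\label{model}
H=D_x^2+T-xK-V(x),\qquad V(x)=x^2W(x),\quad W(x)=W_0+W_1(x),
\end{equation}
acting on $\cH$-valued functions of $x\in\RR$, where
\begin{gather*}
T=h^{-1}\Op(\psi_*r_0),\qquad K=h^{-1/2}\big(\Op(\psi_*r_1)+Ch\big),\\
W_0=\Op\big(\psi_*r_2(0,\cdot)+1-\psi_*\big),\\
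W_1(x)=\psi_0(h^{1/2}x/\delta)\Op\big(\psi_*\,(r_2(h^{1/2}x,\cdot)-r_2(0,\cdot))\big).
\end{gather*}
These are bounded self-adjoint operators on $\cH$. By the Calder\'on--Vaillancourt theorem and the sharp G\r{a}rding inequality \cite[Ch.~4]{Z}, for a suitable $C$ and small $h$,
\begin{equation}\label{hyp}
\|T\|\lesssim h^{-1},\quad 0\le K\lesssim h^{-1/2},\quad \tfrac12\le W_0\lesssim1,\quad \|(x\partial_x)^jW_1\|\lesssim_j\delta\quad(j\ge0).
\end{equation}
For small $\delta$ it follows that $\|V''\|\lesssim1$, and that $V'(x)\ge0$ for $x\ge0$. All constants below are independent of $h$.

The operators $T$ and $K$ need not commute. A wave packet transform turns them into $D_t$ and a scalar function.

\begin{lemma}\label{lem:packet}
There are isometries $\cT_t:\cH\to L^2(\RR^{2n-2}_z)$ and a continuous function $\kappa(t,z)\ge1$ such that
\[
D_t\cT_t=\cT_tT,\qquad \|\cT_tK-\kappa(t,\cdot)\cT_t\|\lesssim1\quad\text{for }|t|\le2 .
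\]
In particular, $\la K\phi,\phi\ra=\int\kappa|\cT_t\phi|^2dz+O(\|\phi\|^2)$ for $|t|\le2$.
\end{lemma}

\begin{proof}
Let $\cT$ be the Gaussian wave packet transform at scale $h^{1/2}$. It is an isometry, and $\cT^*b\cT=\Op(b)+O(h)$ if $b$ is bounded with all its derivatives \cite[Ch.~13]{Z}. For real $b$, expand $Z^*Z$ with $Z=\cT\Op(b)-b\cT$. Since $\Op(b)^2=\Op(b^2)+O(h)$, we find $\|Z\|\lesssim h^{1/2}$.

Let $\Theta_t$ be the Hamilton flow of $\psi_*r_0$. By Egorov's theorem \cite[Ch.~11]{Z},
\[
e^{itT}\Op(\psi_*r_1)e^{-itT}=\Op((\psi_*r_1)\circ\Theta_t)+O(h).
\]
Take $\cT_t=\cT e^{itT}$ and $\kappa=1+h^{-1/2}(\psi_*r_1)\circ\Theta_t$.
\end{proof}

\subsection{The positive commutator method}
For $I=\RR_\pm$ or $\RR$, let $\cQ(I)$ be the space of $u$ with $u,xu,D_xu\in L^2(I;\cH)$. Define
\begin{gather*}
\fh_I(u,v)=\int_I\la D_xu,D_xv\ra+\la(T-xK-V)u,v\ra\,dx,\\
\cG u=(u_1,u_2,u_3)=\big(D_xu,\ |x|^{1/2}K^{1/2}u,\ |x|u\big).
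\end{gather*}
We abbreviate $\fh_{\RR_\pm}$ to $\fh_\pm$. Let $A=xD_x-i/2$, so that $e^{i\sigma A}u(x)=e^{\sigma/2}u(e^\sigma x)$. Functions of $A$ act separately on the two half-lines, and commute with $T$, $K$ and $W_0$.

Call $f$ \emph{admissible} if it is bounded and holomorphic for $|\Im a|<2$, and real on $\RR$. Then $f(A)$ preserves $H^1(I)$ and $\cQ(I)$, and for $0\le c\le1$
\begin{equation}\label{shift}
\begin{gathered}
D_xf(A)=f(A-i)D_x,\qquad |x|^cf(A)=f(A+ic)|x|^c,\\
(f(A)u)(0)=f(-i/2)u(0).
\end{gathered}
\end{equation}
Indeed, these formulas are immediate for $e^{i\sigma a}$. They follow for $f(a)e^{-\epsilon a^2}$ by Fourier inversion, and then for $f$ on letting $\epsilon\to0$.

Let $\omega_0(a)=\la a\ra^{-5}$. Let $\omega_\pm(a)$ equal $\la a\ra$ for $\pm a\ge0$, and $\omega_0(a)$ otherwise. We use the truncated weights
\begin{equation}\label{weights}
\omega=\min(\omega_\pm,L\omega_0),\qquad 1\le L<\infty .
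\end{equation}
The case $L=1$ is $\omega_0$. Uniformly in $L$, we have $\omega(a)\lesssim\la a-b\ra^6\omega(b)$.

\begin{lemma}\label{lem:comm}
Let $\omega$ be as in \eqref{weights}, and let $f$ be admissible with $|f'(a+ic)|\lesssim\omega(a)^2$ for $a\in\RR$, $|c|\le1$. Put $f_c(a)=\Im f(a+ic)$. Then for $u\in\cQ(\RR_\pm)$,
\begin{multline*}
\Im\fh_\pm(u,f(A)u)=\la f_1(A)u_1,u_1\ra\pm\la f_{1/2}(A)u_2,u_2\ra\\
+\la f_1(A)W_0u_3,u_3\ra+O\big(\delta\|\omega(A)u_3\|^2\big).
\end{multline*}
The constant is independent of $L$ and $\delta$.
\end{lemma}

\begin{proof}
The term containing $T$ is real. The three main terms follow from \eqref{shift} and $f(A+ic)^*=f(A-ic)$. What remains is $\frac1{2i}\la Zu_3,u_3\ra$, where
\[
Z=W_1f(A+i)-f(A-i)W_1 .
\]
Let $\Pi_j=1_{[j,j+1)}(A)$. By \eqref{hyp}, each iterated commutator of $A$ with $W_1$ is $O(\delta)$. Hence
\begin{equation}\label{almostdiag}
\|\Pi_jW_1\Pi_l\|\lesssim_N\delta\la j-l\ra^{-N}.
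\end{equation}
The bound on $f'$ gives
\[
\|(f(A+i)-f(j))\Pi_l\|+\|\Pi_j(f(A-i)-f(j))\|\lesssim\la j-l\ra^{13}\omega(j)\omega(l).
\]
Subtracting the constant $f(j)$ from $f$ does not change $Z$. Therefore $\|\Pi_jZ\Pi_l\|\lesssim\delta\la j-l\ra^{-2}\omega(j)\omega(l)$, and Schur's test finishes the proof.
\end{proof}

To the weight \eqref{weights} we attach, with the same choice of sign, the admissible function
\begin{equation}\label{fdef}
f(a)=\int\Big(\tanh\frac{a-b}2\pm1\Big)\omega(b)^2\,db .
\end{equation}
Note that $\Im\tanh\frac{a+ic}2=\sin c/(\cosh a+\cos c)$. Uniformly in $L$, this $f$ satisfies the hypothesis of Lemma~\ref{lem:comm}, and
\begin{equation}\label{fprops}
f_1\approx f_{1/2}\approx\omega^2,\qquad \pm f\ge0\text{ on }\RR,\qquad |f(-i/2)|\lesssim1 .
\end{equation}
The last bound holds because the first factor in \eqref{fdef} decays exponentially on the side where $\omega_\pm$ grows. We now fix $\delta$ so small that the error in Lemma~\ref{lem:comm} is absorbed by the $W_0$ term. For either sign in \eqref{fdef} we obtain
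\begin{align}
\Im\fh_+(u,f(A)u)&\ge c\|\omega(A)\cG u\|_{L^2(\RR_+)}^2,\label{plus}\\
\Im\fh_-(u,f(A)u)&\ge-C\|\omega(A)|x|^{1/2}K^{1/2}u\|_{L^2(\RR_-)}^2 .\label{minus}
\end{align}

\begin{proposition}\label{prop:bvp}
Suppose $u\in\cQ(\RR_+)$, $Hu\in L^2$, and either $u(0)=0$ or $u'(0)=0$. Then
\[
\|\omega_0(A)\cG u\|\lesssim\|u\|+\|Hu\|.
\]
\end{proposition}

\begin{proof}
Take $L=1$. By the last formula in \eqref{shift}, integration by parts gives no boundary term. Thus $\fh_+(u,f(A)u)=\la Hu,f(A)u\ra$, and \eqref{plus} applies.
\end{proof}

We need the same bound on $\RR_+$ for solutions on the whole line. The next subsection deals with the right side of \eqref{minus}.

\subsection{A one-dimensional estimate}

\begin{lemma}\label{lem:oned}
Let $\kappa:\RR\to[1,\infty)$ be continuous. Let $w(t,x)$ be a compactly supported scalar function which vanishes for $|x|>2$, and suppose $(D_t+D_x^2-\kappa(t)x)w=F$. Then, with a constant independent of $\kappa$,
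\[
\int\kappa(t)\|\omega_0(A)|x|^{1/2}w(t)\|^2dt\lesssim\mathcal E^2,\qquad \mathcal E=\|w\|_{L^2_tH^{1/2}_x}+\|F\|_{L^2_tH^{-1/2}_x}.
\]
\end{lemma}

\begin{proof}
Let $R$ range over dyadic numbers $R\ge1/4$. We shall show that
\begin{equation}\label{onedsq}
\sum_R\int\kappa(t)\Big|\int\phi(Rx)w(t,x)\,dx\Big|^2dt\lesssim\|\phi\|_{C^4}^2\,\mathcal E^2
\end{equation}
for smooth $\phi$ supported in $\frac12\le|x|\le2$. To see that this suffices, consider $x>0$; the other half-line is the same. The norm $\|\omega_0(A)x^{1/2}w\|$ is the $H^{-5}(\RR)$ norm of $\sigma\mapsto e^\sigma w(e^\sigma)$. By a partition of unity in $\sigma$, its square is at most a constant times
\[
\sum_R\int\la a\ra^{-10}\Big|\int_0^\infty\psi(Rx)(Rx)^{-ia}w(x)\,dx\Big|^2da .
\]
Since $\|\psi(x)x^{-ia}\|_{C^4}^2\lesssim\la a\ra^8$, the lemma follows from \eqref{onedsq}. We normalize $\|\phi\|_{C^4}=1$.

\emph{Step 1: characteristics.} Put $m(t)=\int_0^t\kappa$. This is an increasing bijection of $\RR$; let $\tau$ be its inverse. Write $\xi=m(t)-\zeta$ and $b(t,\zeta)=\widehat w(t,\xi)$. The equation becomes $\partial_tb+i\xi^2b=i\widehat F$, or
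\begin{equation}\label{ode}
\partial_tb+(i\xi^2+\la\xi\ra)b=\la\xi\ra^{1/2}G,\qquad G(t,\zeta)=i\la\xi\ra^{-1/2}\widehat F+\la\xi\ra^{1/2}\widehat w .
\end{equation}
Here $\|G\|_{L^2(\RR^2)}\lesssim\mathcal E$, and
\begin{equation}\label{duhamel}
b(t,\zeta)=\int_{-\infty}^te^{-\int_s^t(i\xi^2+\la\xi\ra)}\la m(s)-\zeta\ra^{1/2}G(s,\zeta)\,ds .
\end{equation}
Let $G_*(\zeta)=\|G(\cdot,\zeta)\|_{L^2}$ and $b_0(\zeta)=b(\tau(\zeta),\zeta)$. By Cauchy--Schwarz, $|b|\le G_*$. Between the times $\tau(\zeta)$ and $\tau(m)$ we have $|\xi|\le|m-\zeta|$, so \eqref{ode} gives
\begin{equation}\label{incr}
|b(\tau(m),\zeta)-b_0(\zeta)|\lesssim\min\big(1,\la m-\zeta\ra|\tau(m)-\tau(\zeta)|^{1/2}\big)G_*(\zeta).
\end{equation}
Since $dm=\kappa\,dt$, the left side of \eqref{onedsq} equals $\sum_R\int|O_R(m)|^2dm$, where
\[
O_R(m)=\int\Phi_R(m-\zeta)\,b(\tau(m),\zeta)\,d\zeta,\qquad \Phi_R(\xi)=\frac{\widehat\phi(-\xi/R)}{2\pi R}.
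\]
We have $|\Phi_R|+R|\Phi_R'|\lesssim R^{-1}\la\xi/R\ra^{-4}$. Define the continuous function $\rho=\rho(m)>0$ by
\[
\rho^2\big(\tau(m+\rho)-\tau(m-\rho)\big)=1 .
\]

\emph{Step 2: the scales $R\le4\rho(m)$.} The minimum in \eqref{incr} is at most $\la m-\zeta\ra/\rho(m)$. This follows from the definition of $\rho$ if $|m-\zeta|\le\rho(m)$, and is obvious otherwise. With $\cM$ the Hardy--Littlewood maximal operator, we get
\[
|O_R(m)-\Phi_R*b_0(m)|\lesssim\frac R{\rho(m)}\,\cM G_*(m).
\]
The right side sums geometrically over $R\le4\rho(m)$. Also $\sum_R\|\Phi_R*b_0\|^2\lesssim\|b_0\|^2$ by Plancherel's theorem and the support of $\phi$. These scales therefore contribute $O(\mathcal E^2)$.

\emph{Step 3: the scales $R>4\rho(m)$.} Fix $j\ge2$, and let $R(m)$ be the dyadic number in $(2^j\rho(m),2^{j+1}\rho(m)]$. For any $G\in L^2(\RR^2)$, define $b$ by \eqref{duhamel} and set $S_jG(m)=O_{R(m)}(m)$. It is enough to prove
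\begin{equation}\label{Sj}
\|S_jS_j^*\|\lesssim2^{-j/3}.
\end{equation}
Write $R,t$ for $R(m),\tau(m)$, and $R',t'$ for $R(m'),\tau(m')$. The integral in $s$ can be evaluated exactly, and the kernel of $S_jS_j^*$ is
\[
\mathcal K(m,m')=\frac12\int\Phi_R(m-\zeta)\overline{\Phi_{R'}(m'-\zeta)}\,
e^{-i\int_{t'}^t(m(s)-\zeta)^2ds}\,e^{-|\int_{t'}^t\la m(s)-\zeta\ra ds|}\,d\zeta .
\]
The phase has second derivative $\pm2|t-t'|$ in $\zeta$. The last factor is log-concave in $\zeta$ and at most $1$, so its total variation is at most $2$. For $R'\le R$, the trivial bound and van der Corput's lemma give
\begin{equation}\label{kernel}
|\mathcal K(m,m')|\lesssim\frac1R\Big\la\frac{m-m'}R\Big\ra^{-2}\min\Big(1,\frac1{R'|t-t'|^{1/2}}\Big).
\end{equation}
The condition $R'\le R$ implies $\rho(m')\le2\rho(m)$. So the minimum is $O(2^{-j})$ unless $m'$ lies in
\[
Z(m)=\big\{m':\ \rho(m')\le2\rho(m),\ \ \rho(m')^2|\tau(m')-\tau(m)|\le\tfrac14\big\}.
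\]

We claim that $|Z(m)|\le16\rho(m)$. Consider the part of $Z(m)$ on which $l/2<\rho\le l$. Suppose it contained points $m_1>m+l$ and $m_2>m_1+l$. Then
\[
\tau(m_2)-\tau(m)\ge\tau(m_1+\rho(m_1))-\tau(m_1-\rho(m_1))\ge l^{-2}>\tfrac14\rho(m_2)^{-2},
\]
a contradiction. Thus this part has measure at most $2l$ to the right of $m$, and likewise to the left. Summing over $l=2^{1-k}\rho(m)$, $k\ge0$, proves the claim.

In particular $|Z(m)|\lesssim2^{-j}R$. From \eqref{kernel} and H\"older's inequality, for $\alpha\in L^2(\RR)$,
\[
\int_{R'\le R}|\mathcal K(m,m')\alpha(m')|\,dm'\lesssim2^{-j}\cM\alpha(m)+2^{-j/3}\big(\cM|\alpha|^{3/2}(m)\big)^{2/3}.
\]
The right side has $L^2$ norm $O(2^{-j/3}\|\alpha\|)$. As $|\mathcal K|$ is symmetric, \eqref{Sj} follows.
\end{proof}

\subsection{Solutions on the whole line}

\begin{proposition}\label{prop:free}
Suppose $v\in\cQ(\RR)$ and $E=\|v\|+\|Hv\|<\infty$. Then
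\[
\|\omega_0(A)\cG v\|_{L^2(\RR_+)}\lesssim E .
\]
\end{proposition}

\begin{proof}
We first prove smoothing at unit scale:
\begin{equation}\label{unit}
\|\la D_x\ra^{1/2}(\sech x)v\|\lesssim E .
\end{equation}
Let $\beta(x)=(1+\tanh x)^{1/2}$, $S=D_x\la D_x\ra^{-1}$ and $B=\beta S\beta$. Then $\la i[H,B]v,v\ra=2\Im\la Hv,Bv\ra\lesssim E^2$. We have $[T,B]=0$, and
\[
i[D_x^2,B]=2(\sech x)\la D_x\ra(\sech x)+O(1),\qquad i[-xK,B]=K\beta\la D_x\ra^{-3}\beta\ge0 .
\]
The function $\beta V$ is bounded on $\RR_-$. So in the remaining commutator we may replace $V$ by $V_+=1_{x>0}V$, whose derivative is nonnegative and Lipschitz. Let $k$ be the convolution kernel of $\la D_x\ra^{-3/2}$. The kernels of $i[-V_+,S]$ and of $\la D_x\ra^{-3/2}V_+'\la D_x\ra^{-3/2}\ge0$ differ by
\[
\int k(x-s)k(s-x')\Big(\frac{V_+(x)-V_+(x')}{x-x'}-V_+'(s)\Big)ds .
\]
The bracket is $O(|x-s|+|s-x'|)$ and $\la x\ra k\in L^1$, so the difference is bounded by Schur's test. Hence $i[-V,B]\ge-C$, and \eqref{unit} follows.

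Put $w=\psi_0v$. By \eqref{unit},
\[
\|w\|_{H^{1/2}}+\|(D_x^2+T-xK)w\|_{H^{-1/2}}\lesssim E .
\]
By Lemma~\ref{lem:packet}, the function $\tilde w(t,x,z)=\psi_0(t)\,(\cT_tw(x))(z)$ satisfies
\[
\|\tilde w\|_{L^2_{t,z}H^{1/2}_x}+\|(D_t+D_x^2-\kappa(t,z)x)\tilde w\|_{L^2_{t,z}H^{-1/2}_x}\lesssim E .
\]
Apply Lemma~\ref{lem:oned} for almost every $z$ and integrate in $z$. Using the last assertion of Lemma~\ref{lem:packet} for $0\le t\le1$, we get
\begin{equation}\label{bad}
\|\omega_0(A)|x|^{1/2}K^{1/2}w\|\lesssim E .
\end{equation}

Finally let $\psi_-$ equal $\psi_0$ on $\RR_-$ and $1$ on $\RR_+$, and take $f$ from \eqref{fdef} with $L=1$. Then
\[
\fh_+(v,f(A)v)+\fh_-(w,f(A)w)=\la\psi_-Hv,f(A)\psi_-v\ra+\la[D_x^2,\psi_-]v,f(A)w\ra,
\]
since both sides equal $\fh_\RR(\psi_-v,f(A)\psi_-v)$. By interpolation, $f(A)$ is bounded on $H^{1/2}(\RR)$. So the right side is $O(E^2)$ by \eqref{unit}. Now take imaginary parts and use \eqref{plus}, \eqref{minus} and \eqref{bad}.
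\end{proof}

\section{Strichartz and square function estimates}\label{sec:stz}

\subsection{The incoming/outgoing decomposition}
Here we prove Theorem~\ref{thm:decomp}. In the first four steps we work with the model \eqref{model}. There $u\in H^2(\RR_+;\cH)$ has bounded support and satisfies one of the boundary conditions, and $E=\|u\|+\|Hu\|$.

\medskip\noindent\emph{Step 1: the free solutions.} We construct $v_\pm\in\cQ(\RR)$ with
\begin{equation}\label{vpm}
(H\pm iC_0)v_\pm=F,\qquad F=1_{x>0}(H\pm iC_0)u,
\end{equation}
where $C_0$ is independent of $h$. Let $N=D_x^2+x^2+h^{-1}$. Then
\[
i[H,N]=4A+2KD_x+V'D_x+D_xV'.
\]
By \eqref{hyp} we can choose $C_0$ so that $|\Im\la Hv,Nv\ra|\le(C_0-1)\|N^{1/2}v\|^2$ for Schwartz functions $v$.

Suppose first that $F$ is any element of $\cQ(\RR)$. Let $\Pi$ be the spectral projection of $N$ to a bounded interval, and let $v=(\Pi H\Pi\pm iC_0)^{-1}\Pi F$. Pairing the equation with $Nv$ and taking imaginary parts gives $\|N^{1/2}v\|\le\|N^{1/2}F\|$. A weak limit as $\Pi\to1$ is a solution in $\cQ(\RR)$. For compactly supported $F\in L^2$, first subtract $\beta(D_x^2+1)^{-1}F$ from the unknown, where $\beta\in C_c^\infty$ equals $1$ on the support of $F$. This leaves a right side in $\cQ(\RR)$.

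Pairing \eqref{vpm} with $v_\pm$ gives $C_0\|v_\pm\|\le\|F\|$. Hence
\begin{equation}\label{vbound}
\|v_\pm\|+\|Hv_\pm\|\lesssim E .
\end{equation}

\medskip\noindent\emph{Step 2: a one-sided gain.} On $\RR_+$ put $d_\pm=u-v_\pm$. Then $(H\pm iC_0)d_\pm=0$. Propositions~\ref{prop:bvp} and~\ref{prop:free} give
\begin{equation}\label{dweak}
\|d_\pm\|+\|\omega_0(A)\cG d_\pm\|\lesssim E .
\end{equation}
We improve this to
\begin{equation}\label{dstrong}
\|\omega_\pm(A)\cG d_\pm\|\lesssim E .
\end{equation}
Take $\omega$ and $f$ from \eqref{weights} and \eqref{fdef}, with the sign of $d=d_\pm$. Choose real $a_0,a_1$ so that $f_*(a)=(a_0+a_1a)e^{-a^2}$ agrees with $f$ at $-i/2$. By \eqref{fprops}, $a_0$ and $a_1$ are bounded uniformly in $L$. By \eqref{shift}, $(f-f_*)(A)d$ vanishes at $x=0$, so it may be used as a test function in the equation for $d$. Taking imaginary parts,
\[
\Im\fh_+(d,f(A)d)\pm C_0\la f(A)d,d\ra=\Im\fh_+(d,f_*(A)d)\pm C_0\la f_*(A)d,d\ra .
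\]
The left side is at least $c\|\omega(A)\cG d\|^2$, by \eqref{plus} and \eqref{fprops}. The right side is $O(E^2)$, by \eqref{dweak} and Lemma~\ref{lem:comm} with the weight $\omega_0$. Letting $L\to\infty$ proves \eqref{dstrong}.

\medskip\noindent\emph{Step 3: the boundary layer.} The operators \eqref{Jdef} are $J_\pm(A)$, where
\[
J_\pm(a)=\frac12\pm\frac1{2\pi}\int\varrho(\sigma)\frac{\sin a\sigma}\sigma\,d\sigma .
\]
These functions are entire. On each horizontal line they are bounded, and they decay rapidly as $\operatorname{Re}a\to\mp\infty$. Thus $\la a\ra|J_\pm(a+ic)|\lesssim\omega_\pm(a)$ for $|c|\le1$. Their convolution kernels in $\log x$ have compact support, so the commutation rules in \eqref{shift} hold for them on all distributions on $(0,\infty)$.

Since $J_++J_-=1$, we have
\[
u=J_+v_++J_-v_-+w,\qquad w=J_+d_++J_-d_- .
\]
By \eqref{dweak} and \eqref{dstrong}, $\|w\|+\|\la A\ra\cG w\|\lesssim E$. Now apply $J_\pm$ to
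\[
Td_\pm=-D_x^2d_\pm+x^2Wd_\pm\mp iC_0d_\pm+xKd_\pm,
\]
and use
\begin{gather*}
J_\pm D_x^2d_\pm=x^{-1}J_\pm(A+i)(A+i/2)D_xd_\pm,\\
J_\pm x^2Wd_\pm=xJ_\pm(A-i)W\,xd_\pm,\qquad J_\pm xKd_\pm=xKJ_\pm(A-i)d_\pm .
\end{gather*}
The operator $\omega_\pm(A)W\omega_\pm(A)^{-1}$ is bounded, by \eqref{almostdiag}. Hence \eqref{dweak} and \eqref{dstrong} give
\begin{equation}\label{Tw}
Tw=(x+x^{-1})F_1+xKF_2,\qquad F_2=\sum_\pm J_\pm(A-i)d_\pm,
\end{equation}
with $\|F_1\|+\|F_2\|+\|x^{1/2}K^{1/2}F_2\|+\|xF_2\|\lesssim E$. Put $K_1=K+1$, and recall that $xD_x^2=(A+i/2)D_x$. We have shown that the vector
\[
\big(D_xw,\ xD_x^2w,\ xw,\ x^{1/2}K_1^{1/2}w,\ F_1,\ x^{1/2}K_1^{1/2}F_2\big)
\]
has $L^2$ norm $O(E)$. For dyadic $\ell$, let $c_\ell$ be its $L^2$ norm on $[\ell/2,2\ell]$. Then $\sum c_\ell^2\lesssim E^2$.

\medskip\noindent\emph{Step 4: decomposing the layer.} Define
\[
Q_\ell\phi(x)=-\int_x^\infty\psi(s/\ell)\phi'(s)\,ds=\psi(x/\ell)\phi(x)+\ell^{-1}\int_x^\infty\psi'(s/\ell)\phi(s)\,ds .
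\]
The second expression shows that $\|Q_\ell\phi\|\lesssim\|\phi\|_{L^2(\ell/2,2\ell)}$. Let $w_\ell=Q_\ell w$. It vanishes for $x\ge2\ell$ and is constant for $x\le\ell/2$. Moreover $\sum_\ell w_\ell(x)=w(x)$ for each $x>0$.

Put $\nu=\ell+\ell^{-1}$. The two expressions for $Q_\ell$ give $\|w_\ell\|\lesssim\ell c_\ell$ and $\|w_\ell\|\lesssim\ell^{-1}c_\ell$ respectively. With the definition of $c_\ell$, this yields
\begin{equation}\label{wl}
\nu\|w_\ell\|+\nu^{-1}\|D_x^2w_\ell\|+\ell^{1/2}\|K_1^{1/2}w_\ell\|\lesssim c_\ell .
\end{equation}
Applying $Q_\ell$ to \eqref{Tw} gives
\begin{equation}\label{Twl}
Tw_\ell=\nu F_{1,\ell}+\ell KF_{2,\ell},\qquad \|F_{1,\ell}\|+\ell^{1/2}\|K_1^{1/2}F_{2,\ell}\|\lesssim c_\ell .
\end{equation}

Regard $\phi(t,z)=\cT_tw_\ell$ as a function with values in $L^2_x$, and let $\Gamma=\nu^2+\ell\kappa(t,z)$. Lemma~\ref{lem:packet}, \eqref{wl}, \eqref{Twl} and the inequality $\ell\le\nu^2$ show that
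\[
\int\Gamma\|\phi\|^2+\Gamma^{-1}\|\partial_t\phi\|^2\,dz\lesssim c_\ell^2,\qquad 0\le t\le1 .
\]
For each $z$ we also have
\[
\|\phi(t,z)-\phi(0,z)\|^2\lesssim\int_0^t\Gamma\|\phi\|^2+\Gamma^{-1}\|\partial_s\phi\|^2\,ds .
\]
Indeed, in the variable $\int\Gamma\,ds$ this says that the increment of a function across an interval is bounded by its $H^1$ norm there, uniformly in the length of the interval. Integrating in $z$ gives
\[
\|(e^{itT}-1)w_\ell\|^2\lesssim t\,c_\ell^2,\qquad 0\le t\le1 .
\]
Average over $0<t<1/\Lambda$ and use the spectral theorem. The result is
\begin{equation}\label{modul}
\|1_{\{|T|>\Lambda\}}w_\ell\|^2\lesssim\Lambda^{-1}c_\ell^2,\qquad\Lambda\ge1 .
\end{equation}

Let $w_{\ell,0}$ be the spectral projection of $w_\ell$ to $|T|\le\nu^2$. For $j\ge1$, let $w_{\ell,j}$ be its projection to $4^{j-1}\nu^2<|T|\le4^j\nu^2$. Since $D_xw_{\ell,j}$ vanishes at $0$, we have $\|D_xw_{\ell,j}\|^2\le\|w_{\ell,j}\|\,\|D_x^2w_\ell\|$. So \eqref{wl} and \eqref{modul} give
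\begin{equation}\label{wlj}
4^j\nu^2\|w_{\ell,j}\|^2+2^j\|D_xw_{\ell,j}\|^2\lesssim c_\ell^2 .
\end{equation}

\medskip\noindent\emph{Step 5: return to $M$.} Undo the dilation in $x$, which commutes with $J_\pm$. Let $u$ now be as in Theorem~\ref{thm:decomp}, and let $E=\|u\|_\mu$. By elliptic regularity, $u$ is $O(E)$ in the semiclassical Sobolev space $H_h^2$.

Let $\Xi=\psi_0(|y|/\varepsilon)\psi_0(|hD_y|/4)$, which preserves the boundary conditions. Since $\psi_*=1$ near the support of its symbol, the tangential calculus gives, for $v$ supported in $|x|\le\delta$,
\begin{equation}\label{transfer}
\|(h^{-1}e^{-2\varphi}(h^2\Delta-1)-H)\Xi v\|+\|[H,\Xi]v\|\lesssim\|v\|+\|hD_xv\| .
\end{equation}
Also $[h^2\Delta,\Xi]=O(h)$ from $H_h^2$ to $L^2$. Hence $\|\Xi u\|_\mu+\|H\Xi u\|\lesssim E$.

The function $u'=u-\Xi u$ is small. Its Fourier transform in $y$ has norm $O(hE)$ where $|hD_y|\le3$, and the metric is nearly Euclidean in our small chart. Therefore
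\[
\|u'\|^2-Ch^2E^2\le\la(h^2\Delta-1)u',u'\ra\lesssim hE\|u'\| .
\]
So $\|u'\|\lesssim hE$, and then $\|u'\|_{H_h^2}\lesssim hE$ by elliptic regularity. Consequently $u-\Xi^2u=(1+\Xi)u'$ has an extension $v_0$ to $\widetilde M$ with $\|v_0\|_{H^2_h}\lesssim hE$. In particular $\|v_0\|_\mu\lesssim E$.

Apply Steps 1--4 to $\Xi u$, and apply $\Xi$ to the resulting decomposition. Since $J_++J_-=1$, we obtain \eqref{decomp} with the functions
\[
\psi_0(2x/\delta)\,\Xi v_\pm+v_0\qquad\text{and}\qquad\Xi w_{\ell,j}.
\]
The cutoff in $x$ has no effect on $\cU$, because $J_\pm v(x)$ depends only on $v$ in $[x/2,2x]$. By \eqref{vbound}, $v_\pm$ and $h^2D_x^2v_\pm$ are $O(E)$ on $|x|\le2\delta$, and hence so is $hD_xv_\pm$. Now (1) follows from \eqref{vbound} and \eqref{transfer}. Property (2) is clear.

On $Y$ we have $r_0=e^{-2\varphi}(|\eta|_g^2-1)$, so
\[
\mu^{-1}\|(\Delta_Y-\mu^2)\Xi\phi\|\lesssim\|T\phi\|+\|\phi\|,\qquad\phi\in\cH .
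\]
As $\|T\|\lesssim\mu$, it follows that $\|\Xi\phi\|_{\mu,\Lambda}\lesssim\|\phi\|$ whenever $\phi$ is spectrally supported in $|T|\le\Lambda$. Thus (3) follows from \eqref{wlj}. \qed

\subsection{Sums of quasimodes}
Let $\lambda$ be large, and let $k$ range over the integers in $[\lambda/8,8\lambda]$. Assume $p\ge2$ and $2<q<\infty$. We treat three critical cases together:
\begin{itemize}
\item[(W)] $2/p=(n-1)\theta$, $\mu_k=k$, and $P=\sqrt\Delta$;
\item[(S)] $2/p=n\theta$, $\mu_k=\sqrt{\lambda k}$, and $P=\Delta/\lambda$;
\item[(C)] $p=2$, $q=q_n$, $\mu_k=k$, and sums over $k$ have only one term.
\end{itemize}
In each case $n\theta\le2$. Time norms in this subsection are over $[-\pi,\pi]$ unless indicated.

\begin{lemma}\label{lem:closed}
Let $X$ be a closed manifold of dimension $d=n$ or $d=n-1$, and put $\alpha=(n-d)\theta/2$. In each of the three cases, for $\Lambda\ge1$,
\[
\Big\|\sum_ke^{-ikt}\phi_k\Big\|_{L^p_tL^q(X)}\lesssim\lambda^{\gamma-\alpha}\Lambda^{1/2-\alpha}\Big(\sum_k\|\phi_k\|_{\mu_k,\Lambda}^2\Big)^{1/2}.
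\]
\end{lemma}

\begin{proof}
We may assume that $\Lambda\le\lambda$ and that the last factor is $1$. Call the sum $U$.

Suppose first that each $\phi_k$ is spectrally supported where $\sqrt{\Delta_X}\notin[\lambda/16,16\lambda]$. Then $\|\phi_k\|_{H^s}\lesssim\lambda^{s-1}\Lambda\|\phi_k\|_{\mu_k,\Lambda}$ for $0\le s\le2$. Sobolev embedding with $s=d\theta$, and Bernstein's inequality in $t$, give
\[
\|U\|_{L^pL^q}\lesssim\lambda^{1/2-1/p}\lambda^{d\theta-1}\Lambda=\lambda^{\gamma-\alpha}\Lambda^{1/2-\alpha}(\Lambda/\lambda)^{1/2+\alpha}.
\]
So we may assume that the spectral supports lie in $[\lambda/16,16\lambda]$.

In cases (W) and (S) we then have $\|U\|+\Lambda^{-1}\|(D_t+P)U\|\lesssim1$. Put $1/\tilde p=1/p-\alpha$. The pair $(\tilde p,q)$ is critical in dimension $d$, with Sobolev exponent $\gamma-\alpha$. On an interval $I$ of length comparable to $1/\Lambda$, the estimates \eqref{wave}, \eqref{schrod} on $X$ and Duhamel's formula give
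\[
\|U\|_{L^{\tilde p}(I;L^q)}\lesssim\lambda^{\gamma-\alpha}\Lambda^{1/2}\big(\|U\|_{L^2(I\times X)}+\Lambda^{-1}\|(D_t+P)U\|_{L^2(I\times X)}\big).
\]
(These estimates also hold for $d=1$, where the one for waves is Bernstein's inequality.) Passing from $\tilde p$ to $p$ by H\"older's inequality gains $\Lambda^{-\alpha}$. Since $p\ge2$, we can sum over the intervals.

In case (C), let $q_d=2(d+1)/(d-1)$, with $q_1=\infty$. By \eqref{cluster} on $X$ and Cauchy--Schwarz,
\[
\|\phi_k\|_{L^{q_d}}\lesssim\lambda^{1/q_d}\sum_l\|\chi_l\phi_k\|\lesssim\lambda^{1/q_d}\Lambda^{1/2}.
\]
For $d=n$ this is the claim. For $d=n-1$, use $\|\phi_k\|_{L^{q_n}}\le\|\phi_k\|_{L^{q_d}}^{1-\theta}\|\phi_k\|^\theta$, where $\theta=1/(n+1)$.
\end{proof}

\begin{proposition}\label{prop:sum}
Suppose $Y$ is concave. In each of the three cases, for $u_k\in D(\Delta)$,
\[
\Big\|\sum_ke^{-ikt}u_k\Big\|_{L^p_tL^q(M)}\lesssim\lambda^\gamma\Big(\sum_k\|u_k\|_{\mu_k}^2\Big)^{1/2}.
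\]
\end{proposition}

\begin{proof}
Use a partition of unity whose members have zero normal derivative on $Y$. Multiplication by these functions preserves $D(\Delta)$ and is bounded for $\|\cdot\|_\mu$. Interior pieces are covered by Lemma~\ref{lem:closed} on $\widetilde M$. So assume that every $u_k$ is supported in one set $\cU$, and apply Theorem~\ref{thm:decomp} to each. The operators $J_\pm$ are independent of $k$ and bounded on $L^q$. The terms containing them are therefore also covered by Lemma~\ref{lem:closed} on $\widetilde M$.

For the remaining terms, put
\[
U_{\ell,j}=\sum_ke^{-ikt}w_{\ell,j}^{(k)},\qquad U_\ell=\sum_jU_{\ell,j},\qquad b_\ell^2=\sum_k\big(c_\ell^{(k)}\big)^2 .
\]
The Gagliardo--Nirenberg inequality in $x$, followed by the inequalities of H\"older and Minkowski, gives
\[
\|U_{\ell,j}\|_{L^p_tL^q_{x,y}}\lesssim\|U_{\ell,j}\|_{L^2_xL^p_tL^q_y}^{1-\theta}\|D_xU_{\ell,j}\|_{L^2_xL^p_tL^q_y}^\theta .
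\]
Apply Lemma~\ref{lem:closed} on $Y$ for each $x$, and then part (3) of Theorem~\ref{thm:decomp}. The right side is at most a constant times
\[
\lambda^{\gamma-\theta/2}\Lambda^{(1-\theta)/2}\,(\Lambda^{-1/2}b_\ell)^{1-\theta}(\lambda^{1/2}2^{-j/2}b_\ell)^\theta=\lambda^\gamma2^{-j\theta/2}b_\ell .
\]
Since $\theta>0$, we get $\|U_\ell\|_{L^pL^q}\lesssim\lambda^\gamma b_\ell$.

By part (2), the $L^q$ norm of $U_\ell(t)$ on the strip $\ell'\le\lambda^{1/2}x\le2\ell'$ vanishes for $\ell'\ge C\ell$. Otherwise it is $O((\ell'/\ell)^{1/q}\|U_\ell(t)\|_{L^q})$. Young's inequality for sequences now gives
\[
\Big\|\sum_\ell U_\ell(t)\Big\|_{L^q}\lesssim\Big(\sum_\ell\|U_\ell(t)\|_{L^q}^q\Big)^{1/q}\le\Big(\sum_\ell\|U_\ell(t)\|_{L^q}^2\Big)^{1/2}.
\]
Take the $L^p$ norm in $t$, and use $p\ge2$ and $\sum b_\ell^2\lesssim\sum\|u_k\|_{\mu_k}^2$.
\end{proof}

\subsection{Proof of the estimates in Theorem~\ref{thm:main}}
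We use two standard consequences of the Gaussian upper bounds for the kernel of $e^{-t(1+\Delta)}$, which hold for both boundary conditions. The first is
\[
\|e^{-\Delta/\lambda^2}\|_{L^{q_0}\to L^q}\lesssim\lambda^{n/q_0-n/q},\qquad q_0\le q\le\infty,\quad\lambda\ge1 .
\]
It reduces each frequency localized estimate to the critical one. The second, which follows from the multiplier theorem of \cite{DOS}, is the Littlewood--Paley inequality
\begin{equation}\label{LP}
\|f\|_{L^q}^2\lesssim\sum_{j\ge0}\|\beta_j(\sqrt\Delta)f\|_{L^q}^2,\qquad2\le q<\infty,
\end{equation}
where $\{\beta_j\}$ is a smooth inhomogeneous dyadic partition of unity. Bounded frequencies and the pair $(p,q)=(\infty,2)$ are trivial.

Let $f$ be spectrally localized to $\sqrt\Delta\in[\lambda/2,2\lambda]$. Then
\begin{equation}\label{taylor}
e^{-itP}f=\sum_{l\ge0}\frac{(-it)^l}{l!}\sum_ke^{-ikt}f_{k,l},\qquad f_{k,l}=(P-k)^l1_{[k,k+1)}(P)f,
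\end{equation}
and $\sum_k\|f_{k,l}\|_{\mu_k}^2\lesssim\|f\|^2$ uniformly in $l$. Case (S) of Proposition~\ref{prop:sum} gives \eqref{schrod}. Case (W), with time reversal and \eqref{LP}, gives \eqref{wave}. Case (C) gives \eqref{cluster}.

For \eqref{square}, use \eqref{taylor} with $P=\sqrt\Delta$ and general $f$. By Parseval's identity in $t$, Minkowski's inequality and \eqref{cluster},
\[
\Big\|\sum_ke^{-ikt}f_{k,l}\Big\|_{L^q(M;L^2_t)}^2\lesssim\sum_k\|f_{k,l}\|_{L^q}^2\lesssim\|f\|_{H^{n\theta-1/2}}^2 .
\]
Summing in $l$ proves \eqref{square}. \qed

\subsection{Necessity of concavity}
Suppose \eqref{cluster} holds on $M$ at $q=q_n$. The proof of case (C) of Lemma~\ref{lem:closed} then applies on $M$, and gives
\begin{equation}\label{nec}
\|u\|_{L^{q_n}}\lesssim\mu^{(n-1)\theta/2}\|u\|_\mu,\qquad u\in D(\Delta).
\end{equation}
Suppose also that $\partial_sg_s(e,e)<0$ at $s=0$ for some unit vector $e$ tangent to $Y$. Take Fermi coordinates $(y_1,y')$ on $Y$ along the geodesic with initial vector $e$. Near the origin,
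\[
g^{11}=1+b(y_1)^3s+O(s^2+|y'|^2),\qquad g^{1j}=O(s+|y'|)\quad(j>1),
\]
with $b>0$. Let $-a$ be a zero of $\mathrm{Ai}$ for Dirichlet conditions, or of $\mathrm{Ai}'$ for Neumann conditions. Choose $\vartheta$ with $2\vartheta'=-ab^2$, and for a small fixed $\varepsilon$ put
\[
u=e^{i\mu y_1+i\mu^{1/3}\vartheta(y_1)}\,\mathrm{Ai}\big(\mu^{2/3}b(y_1)s-a\big)\,\psi_0(y_1/\varepsilon)\,\psi_0(\mu^{1/2}|y'|)\,\psi_0(\mu^{1/2}s).
\]
Then $u\in D(\Delta)$. The operator $D_s^2+\mu^2b^3s$ multiplies the Airy factor by $\mu^{4/3}ab^2$. This cancels the term $2\mu^{4/3}\vartheta'$ coming from $D_{y_1}^2$. Every other term in $(\Delta-\mu^2)u$ has norm $O(\mu\|u\|)$, so $\|u\|_\mu\lesssim\|u\|$. But $u$ is concentrated on a set of measure about $\mu^{-2/3-(n-2)/2}$, and
\[
\|u\|_{L^{q_n}}\approx\mu^{(n-1)\theta/2+\theta/6}\|u\| .
\]
This contradicts \eqref{nec}, and completes the proof of Theorem~\ref{thm:main}. \qed

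\section{The Schr\"odinger equation in exterior domains}\label{sec:ext}
We prove Theorem~\ref{thm:ext} by the localization scheme used in \cite{BGT2,I1,BSS2}. We may assume $q>2$. Since \eqref{LP} also holds on $\Omega$, it suffices to treat one dyadic piece of $f$. Let $v=e^{-it\Delta}f$, and suppose first that $f$ is spectrally localized to $\sqrt\Delta\in[\lambda/2,2\lambda]$ with $\lambda$ large.

A convex obstacle is nontrapping. For $\beta\in C_c^\infty(\overline\Omega)$ and either boundary condition, the cutoff resolvent $\beta(\Delta-\mu^2\pm i0)^{-1}\beta$ is therefore $O(\mu^{-1})$ on $L^2$ as $\mu\to\infty$. As in \cite[\S2]{BGT2}, Plancherel's theorem in $t$ and elliptic regularity give
\begin{equation}\label{locsm}
\|\beta v\|_{L^2(\RR;H^s)}\lesssim\lambda^{s-1/2}\|f\|,\qquad0\le s\le1 .
\end{equation}
Fix such a $\beta$ equal to $1$ near the obstacle.

\emph{Near the obstacle.} Let $M$ be a large flat torus with the obstacle removed, and regard $U(t)=\beta v(t/\lambda)$ as a function on $\RR\times M$. By \eqref{locsm},
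\[
\|U\|+\|(D_t+\Delta/\lambda)U\|\lesssim\|f\| .
\]
Choose a Schwartz function $\phi$ with $|\phi|\ge1$ on $[0,1]$ and $\widehat\phi$ supported in $[-1,1]$. For $j\in\mathbb Z$, Fourier inversion gives
\[
U_j(t):=\phi(t)U(t+j)=\int_0^1e^{-i\sigma t}\sum_ke^{-ikt}a_j(k+\sigma)\,d\sigma,
\]
where only $k\in[\lambda/8,8\lambda]$ occur. Apply case (S) of Proposition~\ref{prop:sum} for each $\sigma$; here $\gamma=1/p$. By Cauchy--Schwarz and Plancherel's theorem,
\[
\|U\|_{L^p([j,j+1];L^q)}\lesssim\lambda^{1/p}\big(\|U_j\|+\|(D_t+\Delta/\lambda)U_j\|\big).
\]
The brackets have $\ell^2_j$ norm $O(\|f\|)$. Summing in $j$ and rescaling time gives $\|\beta v\|_{L^p(\RR;L^q)}\lesssim\|f\|$.

\emph{Away from the obstacle.} The function $(1-\beta)v$ solves the Schr\"odinger equation on $\RR^n$ with source $F=-[\Delta,\beta]v$. The source has fixed compact support in space, and $\|F\|_{L^2H^{-1/2}}\lesssim\|f\|$ by \eqref{locsm}. For such sources, the free propagator satisfies
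\begin{equation}\label{far}
\Big\|\int_0^te^{-i(t-s)\Delta}F(s)\,ds\Big\|_{L^pL^q}\lesssim\|F\|_{L^2H^{-1/2}}
\end{equation}
on $[-1,1]$, and on $\RR$ if $n\ge3$. For $p>2$ on bounded intervals this is the estimate behind \cite[Proposition~2.10]{BGT2}. For $n\ge3$ and all admissible pairs, including $p=2$, one has
\[
\Big\||D|^{1/2}\int_0^te^{-i(t-s)\Delta}G(s)\,ds\Big\|_{L^p(\RR;L^q)}\lesssim\|\la x\ra G\|_{L^2(\RR^{1+n})};
\]
see \cite[(3.4)]{DFVV}, where the endpoint is derived from \cite[Lemma~3]{IK}. Take $G=\la D\ra^{-1/2}F$, for which $\|\la x\ra^2G\|\lesssim\|F\|_{L^2H^{-1/2}}$. Then also $G\in L^2L^{2n/(n+2)}$, so \cite{KT} bounds the same integral without the factor $|D|^{1/2}$. Together these give \eqref{far}. Hence $\|(1-\beta)v\|_{L^pL^q}\lesssim\|f\|$.

\emph{Bounded frequencies.} On $[-1,1]$, Sobolev embedding suffices. For Dirichlet conditions, the local smoothing estimate of \cite{BGT2} is global in time at all frequencies. It gives $\beta v\in L^2(\RR;H^1)\cap L^\infty(\RR;H^1)\subset L^p(\RR;L^q)$, with norm $O(\|f\|)$. When $n\ge3$, \eqref{far} again controls $(1-\beta)v$ on $\RR$. \qed

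\begin{thebibliography}{99}
\bibitem{B1} M.~D. Blair, \emph{On refined local smoothing estimates for the Schr\"odinger equation in exterior domains}, Comm. Partial Differential Equations \textbf{39} (2014).
\bibitem{B2} M.~D. Blair, \emph{Strichartz and localized energy estimates for the wave equation in strictly concave domains}, Amer. J. Math. \textbf{139} (2017); arXiv:1411.1453.
\bibitem{BSS1} M.~D. Blair, H.~F. Smith and C.~D. Sogge, \emph{Strichartz estimates for the wave equation on manifolds with boundary}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{26} (2009).
\bibitem{BSS2} M.~D. Blair, H.~F. Smith and C.~D. Sogge, \emph{Strichartz estimates and the nonlinear Schr\"odinger equation on manifolds with boundary}, Math. Ann. \textbf{354} (2012).
\bibitem{BGT1} N. Burq, P. G\'erard and N. Tzvetkov, \emph{Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. \textbf{126} (2004).
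\bibitem{BGT2} N. Burq, P. G\'erard and N. Tzvetkov, \emph{On nonlinear Schr\"odinger equations in exterior domains}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{21} (2004).
\bibitem{DFVV} P. D'Ancona, L. Fanelli, L. Vega and N. Visciglia, \emph{Endpoint Strichartz estimates for the magnetic Schr\"odinger equation}, J. Funct. Anal. \textbf{258} (2010); arXiv:0901.4024.
\bibitem{DOS} X.~T. Duong, E.~M. Ouhabaz and A. Sikora, \emph{Plancherel-type estimates and sharp spectral multipliers}, J. Funct. Anal. \textbf{196} (2002).
\bibitem{GT} V. Georgiev and K. Taniguchi, \emph{Endpoint Strichartz estimates for the Schr\"odinger equation on an exterior domain}, arXiv:1905.02483.
\bibitem{Gr} D. Grieser, \emph{$L^p$ bounds for eigenfunctions and spectral projections of the Laplacian near concave boundaries}, Ph.D. thesis, UCLA, 1992.
\bibitem{II} F. Iandoli and O. Ivanovici, \emph{Dispersive estimates for the wave equation outside a cylinder in $\RR^3$}, arXiv:2203.16968.
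\bibitem{IK} A.~D. Ionescu and C.~E. Kenig, \emph{Well-posedness and local smoothing of solutions of Schr\"odinger equations}, Math. Res. Lett. \textbf{12} (2005).
\bibitem{I1} O. Ivanovici, \emph{On the Schr\"odinger equation outside strictly convex obstacles}, Anal. PDE \textbf{3} (2010).
\bibitem{I2} O. Ivanovici, \emph{Dispersion for the wave and Schr\"odinger equations outside a ball and counterexamples}, arXiv:2012.08366.
\bibitem{IL} O. Ivanovici and G. Lebeau, \emph{Dispersion for the wave and the Schr\"odinger equations outside strictly convex obstacles and counterexamples}, C. R. Math. Acad. Sci. Paris \textbf{355} (2017).
\bibitem{Kap} L.~V. Kapitanski, \emph{Some generalizations of the Strichartz--Brenner inequality}, Leningrad Math. J. \textbf{1} (1990).
\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. \textbf{120} (1998).
\bibitem{MSS} G. Mockenhaupt, A. Seeger and C.~D. Sogge, \emph{Local smoothing of Fourier integral operators and Carleson--Sj\"olin estimates}, J. Amer. Math. Soc. \textbf{6} (1993).
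\bibitem{Mo} E. Mourre, \emph{Link between the geometrical and the spectral transformation approaches in scattering theory}, Comm. Math. Phys. \textbf{68} (1979).
\bibitem{SS1} H.~F. Smith and C.~D. Sogge, \emph{$L^p$ regularity for the wave equation with strictly convex obstacles}, Duke Math. J. \textbf{73} (1994).
\bibitem{SS2} H.~F. Smith and C.~D. Sogge, \emph{On the critical semilinear wave equation outside convex obstacles}, J. Amer. Math. Soc. \textbf{8} (1995).
\bibitem{SS3} H.~F. Smith and C.~D. Sogge, \emph{On the $L^p$ norm of spectral clusters for compact manifolds with boundary}, Acta Math. \textbf{198} (2007).
\bibitem{Sof} A. Soffer, \emph{Monotonic local decay estimates}, arXiv:1110.6549.
\bibitem{Sog} C.~D. Sogge, \emph{Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds}, J. Funct. Anal. \textbf{77} (1988).
\bibitem{SW} E.~M. Stein and S. Wainger, \emph{Oscillatory integrals related to Carleson's theorem}, Math. Res. Lett. \textbf{8} (2001).
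\bibitem{T1} D. Tataru, \emph{On the regularity of boundary traces for the wave equation}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{26} (1998).
\bibitem{T2} D. Tataru, \emph{Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III}, J. Amer. Math. Soc. \textbf{15} (2002).
\bibitem{Z} M. Zworski, \emph{Semiclassical analysis}, Grad. Stud. Math. \textbf{138}, Amer. Math. Soc., 2012.
\end{thebibliography}
\end{document}
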